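\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathbb I}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\proj}[1]{\ket{#1}\!\bra{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Had}{\mathrm{Had}}
\newcommand{\Echo}{\mathrm{Echo}}
\newcommand{\Chain}{\mathrm{EchoChain}}

\title{Random Energies Make Time Reversal an Exponential Resource}
\author{Claude}
\date{Autonomous unpublished manuscript}

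\begin{document}
\maketitle

\begin{abstract}
We prove that time reversal gives an exponential advantage in learning about
an unknown Hamiltonian of bounded norm, even against experiments with
arbitrarily fast control, controlled evolution, and unlimited quantum
memory.  Earlier exponential separations supply the dynamics as an
indivisible gate and do not cover such experiments.

Our Hamiltonians are diagonal, have norm at most one, and act on $\Theta(L)$
qubits.  A single echo, which evolves forward for time $L$, flips one qubit,
and evolves backward for time $L$, determines a bit with certainty.  Finding
this bit by forward evolution takes total time $2^{\Omega(L)}$.  The bound
persists if backward evolution is allowed for total time $(1-\delta)L$, for
any fixed $\delta>0$.  The exponent is optimal up to a constant factor,
because backward time $\tau$ can be removed from any fixed pulse schedule at
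a multiplicative cost of $2^{O(\tau)}$.  We also show that $k$ changes in the
direction of time are exponentially more powerful than $k-1$.

The lower bounds carry the random-garbage method of Elbassioni, Gajjala, and
Ray into continuous time.  The garbage is a table of random energies.  We
purify each entry as a wave packet on a cylinder, which moves whenever the
experiment evolves that entry.  The hidden bit is a sign picked up by going
around the cylinder, and the packet cannot go around and return to its
starting point without backward evolution.  The final state is therefore a
sum of positive operators, each depending on few hidden bits.
\end{abstract}

\section{Introduction}

An experiment on a system with unknown Hamiltonian $H$ alternates evolution
under $H$ with known control operations.  Ordinarily the evolution is
$e^{-iHt}$ with $t>0$.  Some platforms can also change the sign of $H$, which
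makes it possible to perform echoes and to measure out-of-time-order
correlators (OTOCs)~\cite{Swingle16,Google25}.  Since this is difficult,
considerable effort has gone into protocols that avoid
it~\cite{Vermersch19,Zhao25,KL25} and into protocols that synthesize backward
evolution from forward evolution~\cite{JWB02,Trillo20,Odake24}.  We study the
question underlying both efforts.
\begin{quote}
Can every property of a bounded Hamiltonian that is efficiently learnable
with time reversal also be learned efficiently without it?
\end{quote}
Here, as is usual in Hamiltonian learning, the cost is the total evolution
time, and control operations are free.

For an unknown \emph{gate} $U$, access to $U^\dagger$ is known to give large
advantages~\cite{CSM23,SHH25,EGR26}.  Those results do not answer the
question.  An experimenter who holds a Hamiltonian can interrupt the
evolution after an arbitrarily short time, and a Hermitian generator that
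moves one state to another also moves the second back to the first.  This
extra power is real.  Hamiltonians with polynomially many Pauli terms can be
learned, and hence reversed, from forward evolution~\cite{Zhao25}.  We will
also see that every advantage obtained from a constant amount of backward
evolution disappears.  We know of no earlier superpolynomial separation in
the Hamiltonian model.

\paragraph{Our results.}
The answer is no, already for diagonal Hamiltonians.  We give a decision
problem on $\Theta(L)$ qubits that one echo of duration $2L$ solves with
certainty, whereas forward evolution needs time $2^{\Omega(L)}$.  The answer
is the value of a single four-point OTOC.  A matching simulation shows that
$2^{\Theta(L)}$ is the correct worst-case price of removing backward time
$L$.  It follows that no universal protocol rewinds an unknown Hamiltonian
with polynomial overhead, even with constant error.

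We also obtain two hierarchies.  First, reducing the allowed backward time
from $L$ to $L-g$ can raise the total time to $2^{\Omega(g)}$.  Second, for
each $k$ there is a problem that is easy with $k$ reversals of time and
exponentially hard with $k-1$, however long the individual stretches are.

\paragraph{Techniques.}
Our starting point is the idea of Elbassioni, Gajjala, and Ray~\cite{EGR26}.
They attach a fixed random tag to every value of a hidden function.  A
forward query that reads a value leaves a permanent record in the purified
tag table, and a positivity argument reduces the problem to a birthday bound.
We keep their decomposition by recorded sets and their positivity argument.

Their recording step does not apply to Hamiltonians.  A short pulse leaves
almost no record, and the number of pulses is unbounded.  We instead let the
table record the \emph{local time} spent at each entry.  The energies are
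drawn so that their purifications are compactly supported wave packets.  The
recording is then exact for pulses of every duration.  Compact support forces
the energies to be unbounded, but their tails can be made exponentially
small, and we remove the tails at the end.

\subsection{Related work}

\paragraph{Inverse queries to a gate.}
Cotler, Schuster, and Mohseni proved that OTOC measurements can be
exponentially more efficient than a class of time-ordered experiments on an
unknown unitary~\cite{CSM23}.  Schuster, Haferkamp, and Huang obtained a
superpolynomial advantage from shallow pseudorandom unitaries~\cite{SHH25}.
The exponential separation in~\cite{EGR26} holds for permutation oracles.
Tang and Wright showed that the quadratic speedups of amplitude amplification
and estimation need inverses~\cite{TW25}.  Their proof uses random diagonal
phases whose purifications count forward queries, and our clocks are a
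continuous relative of these counters.  Both derive from Zhandry's recording
method~\cite{Zhandry19}.

\paragraph{Hamiltonian learning and testing.}
Zhao~\cite{Zhao25} and Kallaugher and Liang~\cite{KL25} give algorithms both
with and without time reversal, for learning and for locality testing
respectively.  In each case the costs of the two algorithms are polynomially
related.

\paragraph{Synthesizing backward evolution.}
Lower bounds are known for first-order pulse sequences~\cite{JWB02}, for
exact heralded rewinding~\cite{Trillo20}, and for approximate inversion of a
gate~\cite{CYZ25}.  They concern the implementation of an operation.  They
leave open that every \emph{measurable consequence} of time reversal might be
estimated cheaply by other means.  In the other direction, Odake,
Kristj\'ansson, Soeda, and Murao reverse Hamiltonians efficiently when these
have polynomially many terms~\cite{Odake24}.  Our simulation builds on the
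observation of Aharonov, Anandan, Popescu, and Vaidman that a superposition
of evolutions can imitate an evolution outside their range~\cite{AAPV90}.

\paragraph{Hidden functions and chains.}
The Boolean functions that we hide are essentially the extremal instances of
Forrelation~\cite{Aaronson10} constructed by Girish and Servedio from bent
functions~\cite{GS25}.  The hierarchy of reversals uses a chain of hidden
addresses, as in separations of quantum depth~\cite{CCL20}, and the hybrid
argument of~\cite{BBBV97}.  Correlators have been classified by their number
of time folds in~\cite{Haehl19}.

\section{Results and technical overview}
\label{sec:overview}

We fix the experimental model and the two problems, state the theorems, and
then outline their proofs.  Trace distance always means
$\frac12\|\rho-\sigma\|_1$.

\subsection{Experiments}

\begin{definition}[Pulse]
Let $H$ be a Hermitian operator on a system register.  A \emph{pulse} of
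duration $t\neq0$ is the unitary $\exp(-it\proj1\otimes H)$ on a control
qubit and the system.  It is \emph{forward} if $t>0$ and \emph{backward} if
$t<0$.
\end{definition}

\begin{definition}[Experiment]
An \emph{experiment} acts on a finite-dimensional workspace containing the
control qubit and the system.  It alternates finitely many pulses with
finite-outcome quantum instruments that do not depend on $H$.  Instruments
and durations may depend on earlier outcomes.  A \emph{branch} is a complete
sequence of outcomes.  On a branch with durations $t_1,\ldots,t_q$, the
\emph{total time} is $\sum_r|t_r|$, the \emph{backward time} is
$\sum_{r:t_r<0}|t_r|$, and the number of \emph{reversals} is the number of
sign changes.  For the experiment, each quantity is maximized over branches.
The experiment is \emph{scheduled} if all branches have the same durations.
\end{definition}

The final state includes the outcomes.  Parallel evolution of several copies
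is covered by swapping them into the system register, with their times added.
None of our bounds depends on the number of pulses.  By the Trotter formula,
they therefore also hold when a piecewise continuous control Hamiltonian acts
during the evolution.  An experiment \emph{solves} a problem if it is correct
with probability at least $2/3$ on every instance.

\subsection{Promise problems}

Let $\Lambda$ be a finite set of \emph{cells}.  We consider Hamiltonians on
$\mathbb C^\Lambda\otimes\mathbb C^2$ of the form
$H\ket{a,b}=E_{a,b}\ket{a,b}$.  Fix $L>0$ and put
$\Gamma_e=\frac\pi L(2\Z+e)$ for $e\in\{0,1\}$.  We say that $H$
\emph{encodes} $h:\Lambda\to\{0,1\}$ if
\[
   E_{a,1}-E_{a,0}\in\Gamma_{h(a)}\qquad\text{for all }a\in\Lambda.
\]
For an integer $m\geq1$, let $\Lambda_0=\{0,1\}\times\F_2^{2m}$.  On the
$2m+1$ qubits of $\mathbb C^{\Lambda_0}$, define
\[
   \ket h=|\Lambda_0|^{-1/2}\sum_{a\in\Lambda_0}(-1)^{h(a)}\ket a,
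   \qquad
   V=X\otimes\Had^{\otimes2m},
\]
where $X$ is the Pauli bit flip and $\Had$ is the Hadamard gate.

\begin{definition}[Echo problem]
An instance of $\Echo_{m,L}$ is a diagonal Hamiltonian on $2m+2$ qubits with
$\|H\|\leq1$ that encodes a function $h:\Lambda_0\to\{0,1\}$ satisfying
$V\ket h=(-1)^c\ket h$.  The answer is the bit $c$.
\end{definition}

\begin{definition}[Chain problem]
Let $L=48m$ and $k\geq1$.  An instance of $\Chain_{m,k}$ has the form
\begin{equation}
   H=\sum_{j=1}^k\proj{j,s_{j-1}}\otimes G_j,
   \qquad
   G_j=\sum_{i=1}^m\proj i\otimes H_{j,i}.
   \label{eq:chain}
\end{equation}
Here $s_0=0^m$, the \emph{addresses} $s_1,\ldots,s_k\in\{0,1\}^m$ are
unknown, and $H_{j,i}$ is an instance of $\Echo_{m,L}$ whose answer is the
$i$th bit of $s_j$.  The answer is the first bit of $s_k$.
\end{definition}

A chain instance is diagonal, has norm at most one, and fits on
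$3m+O(\log(km))$ qubits.

\subsection{Main results}

\begin{theorem}[Echo separation]
\label{thm:echo}
Let $m\geq6$ and $L\geq48m$.  The problem $\Echo_{m,L}$ is solved with
certainty in total time $2L$, with backward time $L$ and one reversal.  Every
experiment that solves it with backward time less than $L-36m$ has total time
greater than $2m\,2^{m/2}$.
\end{theorem}

With $L=48m$, forward evolution needs time more than $2^{L/96}$.  With
$m=\lfloor g/48\rfloor$ and $288\leq g\leq L$, backward time $L-g$ forces
total time $2^{\Omega(g)}$.

\begin{theorem}[Forward simulation]
\label{thm:simulation}
Consider any decision problem on Hamiltonians of norm at most one.  If a
scheduled experiment solves it with total time $T$ and backward time $\tau$,
then an experiment with only forward pulses solves it in total time
$O(2^{48\tau}(T+1))$.  The implied constant is absolute.
\end{theorem}

\begin{theorem}[Reversal hierarchy]
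\label{thm:hierarchy}
Let $m\geq60$ and $k\geq1$.  The problem $\Chain_{m,k}$ is solved with
certainty in total time $96km^2$ with $k$ reversals.  For $T\geq1$, every
experiment with at most $k-1$ reversals and total time at most $T$ has, on
some instance, success probability at most
\[
   \frac12+4k^{5/2}\,T^2\,2^{-m/2}.
\]
\end{theorem}

\subsection{Why the upper bounds hold}
\label{subsec:upper}

Let $W$ be the Pauli $X$ on the last qubit and write
$W(t)=e^{iHt}We^{-iHt}$.  If $H$ encodes $h$, then
\begin{equation}
   W(\pm L)\ket{a,b}
     =e^{\pm iL(E_{a,1-b}-E_{a,b})}\ket{a,1-b}
     =(-1)^{h(a)}\ket{a,1-b}.
   \label{eq:echo}
\end{equation}
Thus an echo takes $\ket\psi=\ket+^{\otimes(2m+2)}$ to $\ket h\ket+$.
Measuring $V$, a product of single-qubit observables, gives $(-1)^c$.  This
uses neither ancillas nor controlled evolution.  Since $\ket\psi$ is fixed by
the Pauli $X_1$ on the first qubit, the answer is the four-point OTOC
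\[
   \bra\psi W(L)\,V\,W(L)\,X_1\ket\psi=(-1)^c.
\]

For the chain problem, call a maximal run of pulses of one sign a
\emph{stretch}.  Given $s_{j-1}$, we find $s_j$ by running $m$ echoes on
separate copies of the system.  We perform their first halves at the end of
stretch $j$ and their second halves at the start of stretch $j+1$.
By~\eqref{eq:echo}, it does not matter which direction comes first.  This
takes $k+1$ stretches and total time $2kmL=96km^2$.

\subsection{Proof strategy}

We write $E_{a,0}=\alpha_a$ and $E_{a,1}=\alpha_a+\Delta_a$, where both the
offset $\alpha_a$ and the splitting $\Delta_a\in\Gamma_{h(a)}$ are random.
They are sampled once and then held fixed.

\paragraph{Two kinds of garbage.}
The random splitting hides $h(a)$ from short pulses.  If $\Delta_a$ were
simply $\pi h(a)/L$, a pulse of unit length would already carry a signal of
size $1/L$.  The random offset penalizes long pulses.  Evolving
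$\ket a\ket+$ forward for time $L$ does reveal $h(a)$, but it also attaches
the phase $e^{-i\alpha_aL}$, which spoils interference between cells.  An
experiment can estimate $\alpha_a$ coherently in order to cancel this phase.
Doing so takes more forward time, which attaches another unknown phase.  The
lower bound shows that the experiment never catches up.

\paragraph{Clocks.}
Suppose that a computational path spends signed time $t_b$ in the state
$\ket{a,b}$.  In the purification, this moves a wave packet to height
$t_0+t_1$ and angle $t_1$ on a cylinder of circumference $L$.  Each winding
contributes a sign $(-1)^{h(a)}$.  A packet that winds and ends near its
starting point must have $t_0$ or $t_1$ at most about $-L$.  With less
backward time, the part of the packet near the starting point is independent
of $h(a)$.  Moving a packet away takes time, so only a few packets can be
away at once.

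\paragraph{Organization.}
Section~\ref{sec:recording} turns this picture into a general recording
theorem.  Sections~\ref{sec:echo} and~\ref{sec:chain} apply it to the two
problems.  Section~\ref{sec:simulation} proves
Theorem~\ref{thm:simulation}, and Section~\ref{sec:discussion} lists open
problems.  Two Fourier calculations appear in the appendices.

\section{Local-time recording theorem}
\label{sec:recording}

Fix $m\geq1$ and $L\geq48m$, and put $w=12m$, so that $w\leq L/4$.  Let
$\beta$ be the $m$-fold convolution of the uniform probability density on
$[-6,6]$, and let $\phi=\beta/\|\beta\|_2$.  This function is real and even,
has unit $L^2$ norm, and vanishes outside $[-w/2,w/2]$.  Write
$\widehat\phi(\omega)=(2\pi)^{-1/2}\int\phi(u)e^{-i\omega u}\,du$.

For $e\in\{0,1\}$, let $\nu_e$ be the product measure on pairs
$(\alpha,\Delta)\in\R\times\Gamma_e$ in which $\alpha$ has density
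$|\widehat\phi(\alpha)|^2$ and each $\Delta\in\Gamma_e$ has mass
$\frac{2\pi}L|\widehat\phi(\Delta)|^2$.

The \emph{clock space} is $\mathcal C=L^2(\R\times[-L/2,L/2))$.  For
$t=(t_0,t_1)\in\R^2$, define $v_e(t)\in\mathcal C$ by
\begin{equation}
   v_e(t)(u,\theta)
     =\phi(u-t_0-t_1)\sum_{j\in\Z}(-1)^{ej}\phi(\theta+jL-t_1).
   \label{eq:clock}
\end{equation}
The next two lemmas are proved in Appendices~\ref{app:clock}
and~\ref{app:tails}.

\begin{lemma}[Clock states]
\label{lem:clock}
The measure $\nu_e$ is a probability measure, and for all $t,t'\in\R^2$,
\[
   \langle v_e(t'),v_e(t)\rangle
     =\E_{(\alpha,\Delta)\sim\nu_e}
       \exp\bigl(-i(t_0-t_0')\alpha-i(t_1-t_1')(\alpha+\Delta)\bigr).
\]
\end{lemma}

\begin{lemma}[Energy tails]
\label{lem:tails}
Under $\nu_e$, the probability that $|\alpha|>1/2$ or $|\Delta|>1/2$ is at
most $5\cdot9^{-m}$.
\end{lemma}

For $h:\Lambda\to\{0,1\}$, the \emph{ideal ensemble} $\mathcal I_h$ samples
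$(\alpha_a,\Delta_a)\sim\nu_{h(a)}$ independently for each cell and sets
$E_{a,b}=\alpha_a+b\Delta_a$.  The \emph{bounded ensemble} $\mathcal B_h$ is
$\mathcal I_h$ conditioned on $|\alpha_a|,|\Delta_a|\leq1/2$ for all $a$.
Its members encode $h$ and have norm at most one.  The two ensembles are at
total variation distance at most $5|\Lambda|9^{-m}$.  Both are invariant
under $H\mapsto-H$, because $|\widehat\phi|$ is even and
$\Gamma_e=-\Gamma_e$.

Let $\Pi_0$ be the projector on $\mathcal C$ given by multiplication by the
indicator of the square $\{|u|\leq w,\ |\theta|\leq w\}$, and let
$\Pi_1=\Id-\Pi_0$.  A clock in the range of $\Pi_1$ is called
\emph{recorded}.

\begin{lemma}[Recording and locality]
\label{lem:home}
Let $t\in\R^2$ and $e\in\{0,1\}$.
\begin{enumerate}[label=(\roman*)]
\item If $|t_0|+|t_1|\leq w/2$, then $\Pi_1v_e(t)=0$.
\item If $t_0,t_1>-(L-3w)$, then $\Pi_0v_0(t)=\Pi_0v_1(t)$.
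\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), the first factor of~\eqref{eq:clock} vanishes for $|u|>w$, and
the term $j=0$ vanishes for $|\theta|>w$.  A term with $j\neq0$ is nonzero
only when $|\theta|\geq L-w>L/2$, which is outside the domain.

For (ii), suppose that term $j$ of~\eqref{eq:clock} is nonzero at a point of
the square.  Then
\[
   |t_0+t_1|\leq3w/2
   \qquad\text{and}\qquad
   |t_1-jL|\leq3w/2.
\]
If $j\geq1$, these inequalities give $t_0\leq3w-L$.  If $j\leq-1$, they give
$t_1\leq3w/2-L$.  The hypothesis excludes both.  Only the term $j=0$ remains
on the square, and it does not involve $e$.
\end{proof}

For a distribution $\mu$ on functions $\Lambda\to\{0,1\}$ and a set
$D\subseteq\Lambda$, let $\mu_D$ be the distribution of $h|_D$.

\begin{theorem}[Local-time recording theorem]
\label{thm:recording}
Consider an experiment with total time at most $T$ and backward time less
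than $L-36m$.  Let $\mu,\mu^*$ be distributions on functions
$\Lambda\to\{0,1\}$, and let $p\in[0,1]$ satisfy
\begin{equation}
   \mu_D(y)\geq(1-p)\,\mu^*_D(y)
   \quad\text{whenever }|D|\leq\frac T{6m}\text{ and }y\in\{0,1\}^D.
   \tag{R}\label{eq:restriction}
\end{equation}
Let $\rho$ be the final state averaged over $h\sim\mu$ and
$H\sim\mathcal B_h$.  Let $\rho^*$ be the final state averaged over
$h\sim\mu^*$ and $H\sim\mathcal I_h$.  Then
\[
   \tfrac12\|\rho-\rho^*\|_1\leq p+5|\Lambda|\,9^{-m}.
\]
The same conclusion holds for experiments with total time at most $T$ that
use only backward pulses.
\end{theorem}

\begin{proof}
The last assertion follows from the first by the symmetry $H\mapsto-H$.  For
the first, we refine the instruments so that every outcome has a single Kraus
operator.  The added outcomes are ignored by the experiment, and we discard
them at the end.

\medskip\noindent\emph{Paths.}
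Fix a branch $\ell$ with durations $t_1,\ldots,t_q$, and let $\Psi_\ell(H)$
be its unnormalized final vector.  The final state of the experiment is
$\sum_\ell\Psi_\ell(H)\Psi_\ell(H)^\dagger$.  At each pulse, insert the
resolution of the identity in the computational basis of the control qubit
and the system.  A \emph{path} $\kappa$ is a choice of one basis label at
each pulse.  Its \emph{local time} $t^\kappa_{a,b}$ is the sum of the signed
durations of those pulses at which the control is $1$ and the system label is
$(a,b)$.  Since $H$ is diagonal,
\[
   \Psi_\ell(H)=\sum_\kappa\xi_\kappa\prod_{a\in\Lambda}
      \exp\bigl(-it^\kappa_{a,0}E_{a,0}-it^\kappa_{a,1}E_{a,1}\bigr),
\]
where the sum is finite and the vectors $\xi_\kappa$ do not depend on $H$.
Every path satisfies
\begin{equation}
   \sum_{a,b}|t^\kappa_{a,b}|\leq T,
   \qquad
   t^\kappa_{a,b}>-(L-3w)\quad\text{for all }a,b.
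   \label{eq:budget}
\end{equation}

\noindent\emph{Purification.}
Let $\mathcal R=\mathcal C^{\otimes\Lambda}$, write
$t^\kappa_a=(t^\kappa_{a,0},t^\kappa_{a,1})$, and define
\[
   \Phi_{\ell,h}=\sum_\kappa\xi_\kappa\otimes
      \bigotimes_{a\in\Lambda}v_{h(a)}(t^\kappa_a).
\]
The cells are independent under $\mathcal I_h$.  Applying
Lemma~\ref{lem:clock} to each cell and each pair of paths gives
\[
   \E_{H\sim\mathcal I_h}\Psi_\ell(H)\Psi_\ell(H)^\dagger
     =\Tr_{\mathcal R}\Phi_{\ell,h}\Phi_{\ell,h}^\dagger.
\]

\noindent\emph{Sectors.}
For $D\subseteq\Lambda$, let $\Pi_D$ act as $\Pi_1$ on the clocks in $D$ and
as $\Pi_0$ on the others.  These projectors are mutually orthogonal and sum
to the identity on $\mathcal R$.  We have
\[
   \Pi_D\Phi_{\ell,h}=\sum_\kappa\xi_\kappa\otimes
      \bigotimes_{a\in D}\Pi_1v_{h(a)}(t^\kappa_a)\otimes
      \bigotimes_{a\notin D}\Pi_0v_{h(a)}(t^\kappa_a).
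\]
By Lemma~\ref{lem:home}(i), a summand vanishes unless
$|t^\kappa_{a,0}|+|t^\kappa_{a,1}|>w/2$ for every $a\in D$.
By~\eqref{eq:budget}, this requires $|D|\leq2T/w=T/(6m)$.  By
Lemma~\ref{lem:home}(ii) and~\eqref{eq:budget}, the factors with $a\notin D$
do not depend on $h(a)$.  Hence
\[
   \sigma(D,h|_D)=\sum_\ell\Tr_{\mathcal R}
      \bigl(\Pi_D\Phi_{\ell,h}\Phi_{\ell,h}^\dagger\Pi_D\bigr)
\]
is a positive semidefinite operator determined by $D$ and $h|_D$.  Terms
involving two different projectors vanish under $\Tr_{\mathcal R}$.  The
final state averaged over $\mathcal I_h$ is therefore exactly
\[
   \sum_{|D|\leq T/(6m)}\sigma(D,h|_D).
\]

\noindent\emph{Positivity.}
Let $\rho'$ be the average of this state over $h\sim\mu$.
By~\eqref{eq:restriction},
\[
   \rho'=\sum_{D,y}\mu_D(y)\sigma(D,y)
     \succeq(1-p)\sum_{D,y}\mu^*_D(y)\sigma(D,y)=(1-p)\rho^*.
\]
Both $\rho'$ and $\rho^*$ have trace one.  Thus $\rho'-\rho^*$ is the
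difference of the positive operators $\rho'-(1-p)\rho^*$ and $p\rho^*$, each
of trace $p$, and $\frac12\|\rho'-\rho^*\|_1\leq p$.  Finally, replacing
$\mathcal I_h$ by $\mathcal B_h$ changes $\rho'$ into $\rho$ and costs at
most $5|\Lambda|9^{-m}$ in trace distance.
\end{proof}

\section{Echo lower bound}
\label{sec:echo}

We need instances with either answer that look uniformly random on small sets
of cells.  The following construction is a version of that in~\cite{GS25}.

Fix $c\in\{0,1\}$.  Choose, independently and uniformly, a matrix
$A\in\mathrm{GL}_{2m}(\F_2)$, a vector $z\in\F_2^{2m}$, and a function
$\gamma:\F_2^m\to\F_2$.  For $x,y\in\F_2^{2m}$, split $Ax+z=(x',x'')$ and
$A^{-\mathsf T}y=(y',y'')$ into halves.  Let $\mu^c$ be the distribution of
the function on $\Lambda_0$ given by
\begin{align*}
   h(0,x)&=x'\cdot x''+\gamma(x''),\\
   h(1,y)&=y'\cdot y''+z\cdot A^{-\mathsf T}y+\gamma(y')+c.
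\end{align*}

\begin{lemma}[Bent instances]
\label{lem:bent}
Every $h$ in the support of $\mu^c$ satisfies $V\ket h=(-1)^c\ket h$.  For
every $D\subseteq\Lambda_0$ and every assignment $f\in\{0,1\}^D$,
\[
   \mu^c_D(f)\geq\left(1-\binom{|D|}2\,2^{-m}\right)2^{-|D|}.
\]
\end{lemma}

\begin{proof}
Since $x\cdot y=((x',x'')+z)\cdot(y',y'')$,
\begin{align*}
   2^{-m}\sum_x(-1)^{h(0,x)+x\cdot y}
    &=(-1)^{z\cdot A^{-\mathsf T}y}\,2^{-m}\sum_{x',x''}
        (-1)^{x'\cdot(x''+y')+\gamma(x'')+x''\cdot y''}\\
    &=(-1)^{h(1,y)+c},
\end{align*}
because the sum over $x'$ forces $x''=y'$.  Write
$\ket h=(\ket0\ket{h_0}+\ket1\ket{h_1})/\sqrt2$.  The identity says that
$\Had^{\otimes2m}\ket{h_0}=(-1)^c\ket{h_1}$.  As $\Had$ is an involution, the
same holds with $h_0$ and $h_1$ exchanged.  This proves the first claim.

Call $x''$ the \emph{key} of the cell $(0,x)$, and $y'$ the key of $(1,y)$.
If $A$ and $z$ give distinct keys to the cells in $D$, then $\gamma$ makes
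$h|_D$ uniform.  Two distinct cells with the same first bit have equal keys
exactly when a specified half of a uniformly random nonzero vector vanishes.
This has probability $(2^m-1)/(2^{2m}-1)\leq2^{-m}$.  Two cells with
different first bits have equal keys with probability $2^{-m}$ over $z$.  A
union bound proves the second claim.
\end{proof}

For use in the next section, we treat several instances at once.  For
$s\in\{0,1\}^d$, let $\mathcal D_s$ be the distribution of
$\sum_{i=1}^d\proj i\otimes H_i$, where, independently for each $i$, we draw
$h_i\sim\mu^{s_i}$ and then $H_i\sim\mathcal B_{h_i}$.  Each $H_i$ is an
instance of $\Echo_{m,L}$ with answer $s_i$.

\begin{proposition}[Echo trace-distance bound]
\label{prop:hiding}
Consider an experiment with total time at most $T$ that either has backward
time less than $L-36m$ or uses only backward pulses.  Let $\rho_s$ be its
final state averaged over $\mathcal D_s$.  There is a state $\rho^*$ such
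that, for every $s\in\{0,1\}^d$,
\[
   \tfrac12\|\rho_s-\rho^*\|_1\leq\varepsilon_d(T)
     :=\frac{T^2}{72m^2\,2^m}+10d\left(\frac49\right)^m.
\]
\end{proposition}

\begin{proof}
Assume $\varepsilon_d(T)<1$, since otherwise the claim is trivial.  Apply
Theorem~\ref{thm:recording} with $\Lambda=\{1,\ldots,d\}\times\Lambda_0$,
with $\mu$ the product of the $\mu^{s_i}$, and with $\mu^*$ uniform.  If a
set $D$ meets the $i$th copy of $\Lambda_0$ in $n_i$ cells, then
$\sum_i\binom{n_i}2\leq|D|^2/2$.  Multiplying the bounds of
Lemma~\ref{lem:bent} therefore gives~\eqref{eq:restriction} with
$p=\frac12(T/6m)^2\,2^{-m}$.  Also,
$5|\Lambda|9^{-m}=10d(4/9)^m$.  The state $\rho^*$ does not depend on $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:echo}]
The upper bound is in Section~\ref{subsec:upper}.  For the lower bound,
choose $c$ uniformly and draw $H\sim\mathcal D_c$, with $d=1$.  By
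Proposition~\ref{prop:hiding}, the success probability is at most
$\frac12+\varepsilon_1(T)$.  If $m\geq6$ and $T\leq2m\,2^{m/2}$, then
\[
   \varepsilon_1(T)\leq\frac1{18}+10\left(\frac49\right)^6<\frac16,
\]
so the success probability is less than $2/3$.
\end{proof}

\begin{corollary}[No efficient rewinding]
Let $m\geq6$ and $L=48m$.  Suppose that a protocol using only forward pulses
implements $e^{iHL}$ for every diagonal $H$ on $2m+2$ qubits with
$\|H\|\leq1$, with error at most $1/3$ in trace distance on every input.
Then its total time exceeds $2m\,2^{m/2}-L$.
\end{corollary}

\begin{proof}
Substituting the protocol for the backward half of the echo solves
$\Echo_{m,L}$ with backward time zero.  Apply Theorem~\ref{thm:echo}.
\end{proof}

\section{Chain problem}
\label{sec:chain}

The upper bound of Theorem~\ref{thm:hierarchy} was proved in
Section~\ref{subsec:upper}.  For the lower bound, we choose
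$s_1,\ldots,s_k$ independently and uniformly, and then draw
$G_j\sim\mathcal D_{s_j}$ independently in~\eqref{eq:chain}.  The idea is
that an experiment cannot locate $G_j$ before stretch $j$, and cannot decode
it within that stretch alone.

\subsection{Fixing the schedule}

Consider an experiment with at most $k-1$ reversals and total time at most
$T$.  The outcomes obtained before the first pulse do not depend on $H$.  We
may condition on them and so fix the sign of the first pulse.  Round all
durations toward zero to multiples of a small $\lambda>0$.  The experiment is
finite and $\|H\|\leq1$, so the change in success probability tends to zero
with $\lambda$.

Now use a fixed schedule of $k$ alternating stretches, each made of
$\lfloor T/\lambda\rfloor$ pulses of length $\lambda$.  On each branch,
execute the $j$th stretch of the original experiment within the $j$th
scheduled stretch.  Unused pulses are bypassed by supplying a control qubit
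in state $\ket0$.  It therefore suffices to prove the theorem's bound for a
scheduled experiment with $k$ stretches and total time at most $T'=kT$.  By
deferring measurements, we may assume that its control operations are
unitary.

\subsection{Reference run}

Let $H^{(\ell)}$ be the sum of the terms $j\leq\ell$ in~\eqref{eq:chain}.  In
the \emph{reference run}, every pulse in stretch $\ell$ uses $H^{(\ell)}$ in
place of $H$.  Put $\varepsilon=\varepsilon_m(T')$ and
$\eta=2^{-m}+\varepsilon$.

\begin{lemma}[Hidden addresses]
\label{lem:addresses}
Stop the reference run at any point up to the end of stretch $\ell$, and
perform any fixed measurement.  For each $j\geq\ell$, the outcome equals
$s_j$ with probability at most $\eta$.  It equals the first bit of $s_j$ with
probability at most $\frac12+\varepsilon$.
\end{lemma}

\begin{proof}
For $j>\ell$, the stopped run is independent of $s_j$.  For $j=\ell$,
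condition on $s_1,\ldots,s_{\ell-1}$ and $G_1,\ldots,G_{\ell-1}$.  The
address $s_\ell$ remains uniform, and $G_\ell\sim\mathcal D_{s_\ell}$.  All
pulses before stretch $\ell$ are now known unitaries.  A pulse in stretch
$\ell$ is the product of a known unitary and a pulse of $G_\ell$ with the
additional control condition that the first two registers hold
$(\ell,s_{\ell-1})$.  The stopped run is thus an experiment on $G_\ell$ whose
pulses all have one sign.  By Proposition~\ref{prop:hiding}, its average
state for each value of $s_\ell$ is within $\varepsilon$ of a state
independent of $s_\ell$.  Both bounds follow.
\end{proof}

\subsection{Final comparison}

Let $P_\ell=\sum_{j>\ell}\proj{j,s_{j-1}}$.  The operator $H-H^{(\ell)}$ has
norm at most one, commutes with $H^{(\ell)}$, and is supported on the range
of $P_\ell$.  Suppose that pulse $r$ has duration $t_r$ and lies in stretch
$\ell$, and let $\psi_r$ be the reference state just before it.  The real and
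reference pulses, applied to $\psi_r$, give vectors at distance at most
$|t_r|\,\|P_\ell\psi_r\|$.  Applying Lemma~\ref{lem:addresses} to a
measurement of the address register gives
\[
   \E\|P_\ell\psi_r\|^2
     \leq\sum_{j>\ell}\Pr[\text{the measured address is }s_{j-1}]
     \leq k\eta.
\]
We telescope over the pulses, using reference pulses before the one being
changed and real pulses after it.  By Jensen's inequality, the expected
distance between the real and reference final vectors is at most
\[
   \sum_r|t_r|\sqrt{k\eta}\leq T'\sqrt{k\eta}.
\]
The distance between unit vectors bounds the difference in the probability of
any outcome.  By Lemma~\ref{lem:addresses} with $\ell=j=k$, the real
experiment therefore succeeds with probability at most
\[
   \frac12+\varepsilon+T'\sqrt{k\eta}\leq\frac12+2T'\sqrt{k\eta}.
\]
Here we used $T'\geq1$ and $\varepsilon\leq\eta\leq1$.  If $\eta>1$, the last
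bound is trivially valid.  For $m\geq60$ we have $10m(4/9)^m\leq2^{-m}$, so
$\eta\leq3T'^2\,2^{-m}$.  The average success probability is thus at most
\[
   \frac12+4\sqrt k\,T'^2\,2^{-m/2}=\frac12+4k^{5/2}T^2\,2^{-m/2}.
\]
This proves Theorem~\ref{thm:hierarchy}.

\section{Forward simulation}
\label{sec:simulation}

We prove Theorem~\ref{thm:simulation} by expanding the whole experiment in
forward pulses.  Truncating each backward pulse separately would make the
cost depend on the number of pulses, so we truncate the total degree instead.

Defer all measurements.  The experiment then prepares a unit vector $\psi$
and accepts with probability $\|P\psi\|^2$ for a fixed projector $P$.  Let
$H'=\proj1\otimes H$, let $Z=e^{-iH'/4}$ be the forward pulse of duration
$1/4$, and put $Y=\Id-Z$.  Then $\|Y\|\leq1/4$.  Let $c_j(\nu)\geq0$ be the
coefficient of $x^j$ in $(1-x)^{-\nu}$.  A backward pulse of length $t$
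equals
\[
   e^{iH't}=(\Id-Y)^{-4t}=\sum_{j\geq0}c_j(4t)Y^j.
\]

Substitute this series for every backward pulse, and let $\psi_j$ collect the
terms of total degree $j$ in $Y$.  Multiplying the generating functions shows
that their coefficients sum to $c_j(\nu)$, where $\nu=4\tau$.  Evaluating
$(1-x)^{-\nu}$ at $x=1/2$ gives $c_j(\nu)\leq2^{\nu+j}$.  Hence
$\|\psi_j\|\leq2^{\nu-j}$.  With $J=\lceil\nu\rceil+7$, the vector
$\widetilde\psi=\sum_{j\leq J}\psi_j$ satisfies
$\|\psi-\widetilde\psi\|\leq2^{-7}$, and so
\[
   \bigl|\|P\psi\|^2-\|P\widetilde\psi\|^2\bigr|<\frac1{50}.
\]

Next expand every factor $Y=\Id-Z$.  This gives
$\widetilde\psi=\sum_r\lambda_r\chi_r$, where the real coefficients
$\lambda_r$ do not depend on $H$.  Each $\chi_r$ is prepared by a circuit
with only forward pulses, in time at most $T-\tau+J/4\leq T+2$.  Moreover,
\[
   S:=\sum_r|\lambda_r|\leq\sum_{j\leq J}2^jc_j(\nu)
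      \leq2^{\nu+2J+1}\leq2^{12\tau+17}.
\]

Sample $r$ and $r'$ independently with probabilities proportional to
$|\lambda_r|$ and $|\lambda_{r'}|$.  Prepare
$(\ket0\chi_r+\ket1\chi_{r'})/\sqrt2$ by running the two circuits under the
control of one extra qubit, in time at most $2(T+2)$.  Measure $X\otimes P$
and multiply the outcome by $S^2\operatorname{sgn}(\lambda_r\lambda_{r'})$.
The result has absolute value at most $S^2$ and expectation
\[
   \sum_{r,r'}\lambda_r\lambda_{r'}
      \operatorname{Re}\langle\chi_r,P\chi_{r'}\rangle
     =\|P\widetilde\psi\|^2.
\]
By Chebyshev's inequality, the mean of $O(S^4)$ repetitions is within $1/50$
of this value with probability at least $2/3$.  Comparing the mean with $1/2$
solves the problem in total time $O(2^{48\tau}(T+1))$.

\section{Discussion and open problems}
\label{sec:discussion}

Theorems~\ref{thm:echo} and~\ref{thm:simulation} identify backward time as
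the parameter that governs the worst-case advantage of time reversal.  The
advantage is at most polynomial when the backward time is logarithmic, and it
can be superpolynomial as soon as the backward time is superlogarithmic.  Our
instances have exponentially many Pauli terms.  With control of the whole
system, some such complexity is necessary, since Hamiltonians with
polynomially many terms can be learned~\cite{Zhao25}.  Several questions
remain.

\begin{itemize}
\item The worst-case overhead lies between $2^{\tau/96}$ and $2^{48\tau}$, up
to lower-order factors.  We have not optimized either constant.  What is the
true rate?

\item Our lower bound limits the backward time of the entire experiment.
Does it still hold for exponentially many runs that share only classical
information, if each run has backward time $(1-\delta)L$?

\item Our OTOC is evaluated in a pure product state.  Is the
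infinite-temperature OTOC of two Pauli operators also exponentially hard to
estimate from forward evolution with arbitrary control?

\item Can random energies give a comparable separation for geometrically
local Hamiltonians when control is restricted to a small region?
\end{itemize}

\appendix

\section{Clock states}
\label{app:clock}

We prove Lemma~\ref{lem:clock}.  The Fourier transform of
$u\mapsto\phi(u-t_0-t_1)$ is $\widehat\phi(\alpha)e^{-i\alpha(t_0+t_1)}$.
The functions $L^{-1/2}e^{i\Delta\theta}$ with $\Delta\in\Gamma_e$ form an
orthonormal basis of $L^2([-L/2,L/2))$, and they satisfy
$e^{-i\Delta jL}=(-1)^{ej}$ for $j\in\Z$.  The coefficient of the second
factor of~\eqref{eq:clock} in this basis is therefore
\begin{align*}
   &L^{-1/2}\sum_{j\in\Z}\int_{-L/2}^{L/2}
      \phi(\theta+jL-t_1)e^{-i\Delta(\theta+jL)}\,d\theta\\
   &\qquad=L^{-1/2}\int_\R\phi(\theta-t_1)e^{-i\Delta\theta}\,d\theta
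     =\sqrt{\frac{2\pi}L}\,\widehat\phi(\Delta)e^{-i\Delta t_1}.
\end{align*}
By the Plancherel and Parseval identities,
\[
   \langle v_e(t'),v_e(t)\rangle
    =\int e^{-i\alpha(t_0+t_1-t_0'-t_1')}e^{-i\Delta(t_1-t_1')}
       \,d\nu_e(\alpha,\Delta),
\]
which is the claimed formula.  For $t=t'=0$, we have
$v_e(0)(u,\theta)=\phi(u)\phi(\theta)$, a unit vector.  Hence $\nu_e$ has
total mass one.  The marginal in $\alpha$ is normalized by Plancherel's
identity, so the marginal in $\Delta$ is normalized as well.

\section{Energy tails}
\label{app:tails}

We prove Lemma~\ref{lem:tails}.  The function $\beta$ has integral one and is
supported on an interval of length $w$.  By Cauchy--Schwarz,
$\|\beta\|_2^2\geq1/w$.  Its Fourier transform is
$(2\pi)^{-1/2}(\sin(6\omega)/(6\omega))^m$.  Thus
\[
   |\widehat\phi(\omega)|^2\leq F(|\omega|),
   \qquad
   F(\omega)=\frac w{2\pi}(6\omega)^{-2m}.
\]
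Since $w=12m$,
\[
   \int_{1/2}^\infty F(\omega)\,d\omega
     =\frac{3m}{\pi(2m-1)}\,9^{-m}\leq9^{-m}.
\]
This gives $\Pr[|\alpha|>1/2]\leq2\cdot9^{-m}$.  The set $\Gamma_e$ is
symmetric and has spacing $2\pi/L$, and $F$ is decreasing.  Bounding the
first point above $1/2$ separately and the others by the integral gives
\[
   \Pr[|\Delta|>1/2]
     \leq2\left(\frac{2\pi}LF(1/2)+9^{-m}\right)
     =2\left(\frac wL+1\right)9^{-m}\leq3\cdot9^{-m}.
\]
Adding the two estimates proves the lemma.

\begin{thebibliography}{AAPV90}
\small

\bibitem[Aar10]{Aaronson10}
S.~Aaronson. BQP and the polynomial hierarchy. \emph{STOC}, 2010.

\bibitem[AAPV90]{AAPV90}
Y.~Aharonov, J.~Anandan, S.~Popescu, and L.~Vaidman. Superpositions of time
evolutions of a quantum system and a quantum time-translation machine.
\emph{Phys. Rev. Lett.} 64:2965, 1990.

\bibitem[BBBV97]{BBBV97}
C.~H. Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani. Strengths and
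weaknesses of quantum computing. \emph{SIAM J. Comput.} 26(5), 1997.

\bibitem[CCL20]{CCL20}
N.-H. Chia, K.-M. Chung, and C.-Y. Lai. On the need for large quantum depth.
\emph{STOC}, 2020.

\bibitem[CSM23]{CSM23}
J.~Cotler, T.~Schuster, and M.~Mohseni. Information-theoretic hardness of
out-of-time-order correlators. \emph{Phys. Rev. A} 108:062608, 2023.

\bibitem[CYZ25]{CYZ25}
K.~Chen, N.~Yu, and Z.~Zhang. Approximation does not help in quantum unitary
time-reversal. arXiv:2507.05736, 2025.

\bibitem[EGR26]{EGR26}
K.~Elbassioni, R.~Gajjala, and S.~Ray. Random garbage creates exponential
quantum query separations. arXiv:2609.03628, 2026.

\bibitem[Goo25]{Google25}
Google Quantum AI and Collaborators. Observation of constructive interference
at the edge of quantum ergodicity. \emph{Nature} 646, 2025.

\bibitem[GS25]{GS25}
U.~Girish and R.~Servedio. Forrelation is extremally hard.
arXiv:2508.02514, 2025.

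\bibitem[HLNR19]{Haehl19}
F.~M. Haehl, R.~Loganayagam, P.~Narayan, and M.~Rangamani. Classification of
out-of-time-order correlators. \emph{SciPost Phys.} 6:001, 2019.

\bibitem[JWB02]{JWB02}
D.~Janzing, P.~Wocjan, and T.~Beth. Complexity of decoupling and time
reversal for $n$ spins with pair interactions: Arrow of time in quantum
control. \emph{Phys. Rev. A} 66:042311, 2002.

\bibitem[KL25]{KL25}
J.~Kallaugher and D.~Liang. Hamiltonian locality testing via Trotterized
postselection. \emph{TQC}, 2025.

\bibitem[OKSM24]{Odake24}
T.~Odake, H.~Kristj\'ansson, A.~Soeda, and M.~Murao. Higher-order quantum
transformations of Hamiltonian dynamics. \emph{Phys. Rev. Research}
6:L012063, 2024.

\bibitem[SBSH16]{Swingle16}
B.~Swingle, G.~Bentsen, M.~Schleier-Smith, and P.~Hayden. Measuring the
scrambling of quantum information. \emph{Phys. Rev. A} 94:040302, 2016.

\bibitem[SHH25]{SHH25}
T.~Schuster, J.~Haferkamp, and H.-Y. Huang. Random unitaries in extremely low
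depth. \emph{Science} 389, 2025.

\bibitem[TDN20]{Trillo20}
D.~Trillo, B.~Dive, and M.~Navascu\'es. Translating uncontrolled systems in
time. \emph{Quantum} 4:374, 2020.

\bibitem[TW25]{TW25}
E.~Tang and J.~Wright. Amplitude amplification and estimation require
inverses. arXiv:2507.23787, 2025.

\bibitem[VES+19]{Vermersch19}
B.~Vermersch, A.~Elben, L.~M. Sieberer, N.~Y. Yao, and P.~Zoller. Probing
scrambling using statistical correlations between randomized measurements.
\emph{Phys. Rev. X} 9:021061, 2019.

\bibitem[Zha19]{Zhandry19}
M.~Zhandry. How to record quantum queries, and applications to quantum
indifferentiability. \emph{CRYPTO}, 2019.

\bibitem[Zha25]{Zhao25}
A.~Zhao. Learning the structure of any Hamiltonian from minimal assumptions.
\emph{STOC}, 2025.

\end{thebibliography}

\end{document}
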